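# Curvature-driven wrinkling of thin elastic shells in the optimal range of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** When does a floating shell choose its shape by covering as much area as it can? Tobasco derived this rule by $\Gamma$-convergence for strictly star-shaped shells of bounded curvature, assuming that $(b/k)^{1/10}\ll\gamma_{\rm eff}=2\sqrt{bk}+\gamma$. Here $b$, $k$ and $\gamma$ measure bending, substrate stiffness and surface tension. We obtain the same limit for every Lipschitz domain and every $W^{2,2}$ shell, replacing this condition by $b^\alpha\lesssim\gamma_{\rm eff}$ for some $\alpha<1$. The result is false for $\alpha=1$. The proof rests on origami whose creases are rounded into cylinders and whose vertices are replaced by smaller origami. The same construction confines a von Kármán plate of thickness $h$ with energy $O(h^\beta)$ for every $\beta<2$, so the crumpling exponent $5/3$ is not optimal in that model.

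## 1 Introduction

A curved shell placed on water must dispose of excess length in order to lie flat, and it does so by wrinkling. Tobasco [12] showed that the leading order energy of this process is proportional to the area lost to the wrinkles, and deduced the layout of the patterns from the resulting convex problem. His lower bound is very general. His upper bound uses piecewise herringbones, whose walls stretch the shell, and it applies only when that stretching is negligible. The experiments and simulations in [13] agree with the predicted patterns but violate this restriction. The authors of [13] ask for the largest parameter regime in which the limiting problem can be derived.

This question is tied to crumpling. Conti and Maggi [6] confined a flat sheet of thickness $h$ with energy $O(h^{5/3})$ by smoothing origami into the ridges of [9]. Vizzari [15] recently proved the same bound for von Kármán plates. The exponent is optimal for a single clamped ridge [6, 14], and its optimality for confinement is listed as open in [5, 15]. If ridges were the cheapest way to confine a sheet, their cost would limit the range of the wrinkling theory.

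We show that they are not. Stretching can be made smaller than any power of the wrinkle wavelength, with no change to the leading order bending and substrate energies. This answers the question from [13] at the level of exponents.

### 1.1 Preliminaries

#### 1.1.1 The energy and its limit

The shell is the graph of $p$ over $\Omega\subset\mathbb R^2$. As in [12], displacements $(u,w)\in W^{1,2}(\Omega;\mathbb R^2)\times W^{2,2}(\Omega)$ have energy

$$
\begin{aligned}
E_{b,k,\gamma}(u,w)={}&\frac12\int_\Omega\Big|e(u)+\frac12\nabla w\otimes\nabla w-\frac12\nabla p\otimes\nabla p\Big|^2+\frac b2\int_\Omega|\nabla^2w-\nabla^2p|^2\\
&+\frac k2\int_\Omega w^2+\gamma\Big(\int_\Omega\frac12|\nabla p|^2-\int_{\partial\Omega}u\cdot\hat\nu\Big),
\end{aligned}
$$

where $e(u)$ is the symmetric gradient. The energy is $+\infty$ on the rest of $BD(\Omega)\times W^{1,2}(\Omega)$. Call $u\in BD(\Omega)$ *tension-free* if the measure $\mu=\nabla p\otimes\nabla p\,dx-2e(u)$ is non-negative. For such $u$, set

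$$
E_{\rm eff}(u,0)=\int_\Omega\frac12|\nabla p|^2-\int_{\partial\Omega}u\cdot\hat\nu=\frac12\operatorname{tr}\mu(\Omega),
$$

and set $E_{\rm eff}=+\infty$ in all other cases. We write $\gamma_{\rm eff}=2\sqrt{bk}+\gamma$, and $\mathcal R$ for the infinitesimal rigid motions.

#### 1.1.2 Deficits, curvature and slack

A *pair* is a continuous $(u,w)$ with $e(u)$ and $\nabla w$ locally bounded. Given a symmetric matrix field $g$, define the *deficit* of the pair and the *curvature* of $g$ by

$$
\mathcal D_g(u,w)=g-2e(u)-\nabla w\otimes\nabla w,\qquad \mathcal K(g)=\partial_{12}g_{12}-\tfrac12(\partial_{11}g_{22}+\partial_{22}g_{11}).
$$

For $w\in W^{2,2}$ we have $\mathcal K(\nabla w\otimes\nabla w)=\det\nabla^2w$. Write $g\simeq g'$ if $g-g'=2e(v)$ for some $v$. On a disc or the plane, this holds exactly when $\mathcal K(g)=\mathcal K(g')$. Note that

$$
\nabla(w+z)\otimes\nabla(w+z)\simeq\nabla w\otimes\nabla w-2z\nabla^2w+\nabla z\otimes\nabla z.\tag{1.1}
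$$

For continuous $g$ and a disc $B$, let $[g]_B$ be the infimum of $\|R\|_{L^\infty(B)}$ over continuous $R\simeq g$ on $B$. Take $R_{11}=R_{22}=0$, and let $R_{12}$ be the double primitive of $\mathcal K(g)$ based at the center. This gives

$$
[g]_B\le2\int_B|\mathcal K(g)|.\tag{1.2}
$$

We write $S[\xi]=\xi\cdot S\xi$. For continuous $g$, the *two-point deficit* of a pair is

$$
D(x,y)=\int_0^1g(x+t\Delta x)[\Delta x]\,dt-2\Delta u\cdot\Delta x-(\Delta w)^2,
$$

where $\Delta$ denotes the increment from $x$ to $y$. The case $g=0$ is used in [15]. The function $D$ is continuous, and for a.e. segment

$$
D(x,y)=\int_0^1\mathcal D_g(u,w)(x+t\Delta x)[\Delta x]\,dt+\operatorname{Var}_{t\in[0,1]}\big(\Delta x\cdot\nabla w(x+t\Delta x)\big).\tag{1.3}
$$

A matrix or field $S$ is *$\Lambda$-isotropic* if $S\ge\Lambda^{-1}(\operatorname{tr}S)Id\ge0$. We refer to an isotropic part of a deficit as *slack*. Where such a field is non-zero, $|\nabla\sqrt S|$ is comparable to $|\nabla S|/\sqrt{\operatorname{tr}S}$. Hence $|\nabla\sqrt{S+S'}|\lesssim|\nabla\sqrt S|+|\nabla\sqrt{S'}|$ for isotropic $S,S'$.

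We will extend perturbations by zero from an open set $U$. Let $t=\operatorname{dist}(\cdot,\partial U)$. If $e(v)$ is bounded and $v=O(t)$, a cutoff argument shows that the extension has strain $e(v)1_U$. If $\nabla^2z$ is bounded, $\nabla z=O(t)$ and $z=O(t^2)$, the extension of $z$ is in $W^{2,\infty}_{\rm loc}$.

### 1.2 Statement and discussion of results

**Assumptions.** We keep the basic assumptions of [12]:

$$
\begin{gathered}
\Omega\text{ is a bounded Lipschitz domain},\qquad p\in W^{2,2}(\Omega),\\
b\in(0,1],\quad k>0,\quad\gamma\in[0,1],\qquad b/k,\ \gamma/k,\ \gamma_{\rm eff}\to0.
\end{gathered}\tag{1.4}
$$

Our only further assumption is that

$$
b^\alpha\lesssim\gamma_{\rm eff}\quad\text{for some }\alpha\in(0,1).\tag{1.5}
$$

#### 1.2.1 The range of the limiting area problem

**Theorem 1.1.** *Assume (1.4) and (1.5). Then $\gamma_{\rm eff}^{-1}E_{b,k,\gamma}$ is equi-coercive and $\Gamma$-converges to $E_{\rm eff}$ in the weak-$*$ topology of $BD(\Omega)/\mathcal R\times W^{1,2}(\Omega)$.*

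Theorem 1.1 of [12] reaches this conclusion when $\Omega$ is strictly star-shaped, $p\in W^{2,\infty}$, and $(b/k)^{1/10}\ll\gamma_{\rm eff}$. We remove the first two hypotheses. Since $b=\sqrt{b/k}\sqrt{bk}$, condition (1.5) holds whenever $(b/k)^N\lesssim\gamma_{\rm eff}$ for some finite $N$. It holds automatically if $k$ is bounded below.

For example, let $\gamma=0$ and $k=b^s$. Then (1.4) asks that $-1<s<1$. The result of [12] covers $-1<s<-2/3$, while Theorem 1.1 covers the whole interval.

It follows that $\gamma_{\rm eff}^{-1}\min E_{b,k,\gamma}\to\min E_{\rm eff}$, and that the limits of almost minimizers are the minimizers of $E_{\rm eff}$. The analysis of the limiting problem in [12] therefore describes almost minimizers throughout this larger range.

Assumption (1.4) already gives $b\ll\gamma_{\rm eff}$. The next result thus shows both that (1.5) cannot be dropped and that its range of exponents is optimal.

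**Theorem 1.2.** *Let $\Omega$ be the unit disc and $p=|x|^2/2$. There is a sequence of parameters satisfying (1.4), with $\gamma=0$, along which $\gamma_{\rm eff}^{-1}\inf E_{b,k,\gamma}\to\infty$.*

#### 1.2.2 Confinement below the energy of ridges

**Theorem 1.3.** *Let $\Omega$ be bounded and Lipschitz, and let $(u_0,w_0)\in C^1(\overline\Omega)$ satisfy $e(u_0)+\frac12\nabla w_0\otimes\nabla w_0\le0$. Fix $\beta\in(0,2)$ and $r>0$. For all small $h$ there are smooth $(u_h,w_h)$ within uniform distance $r$ of $(u_0,w_0)$ such that*

$$
\int_\Omega\Big|e(u_h)+\frac12\nabla w_h\otimes\nabla w_h\Big|^2+h^2|\nabla^2w_h|^2\le Ch^\beta,
$$

*with $C$ independent of $h$.*

The main theorem of [15] is the case $\beta=5/3$, and it is noted there that $\beta=2$ is impossible in general. There is no conflict with the lower bounds for a ridge, which hold its endpoints fixed.

Freeing those endpoints is the main idea of this paper. A crease can be rounded into a cylinder of width $d$ without any stretching, at a cost $\int|\nabla^2w|^2\sim1/d$. We show that the cylinders meeting at a vertex can be joined by a patch of size $d$ which has slack. That patch is then filled with smaller rounded origami. Since $\int|\nabla^2w|^2$ is scale invariant in two dimensions, $J$ generations cost $C_J/d$ and leave an unresolved area of only $C_Jd^{2J}$.

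#### 1.2.3 Open questions

We do not track the growth of $C_J$, so we do not locate the threshold within the window $\gamma_{\rm eff}=b^{1-o(1)}$. For the same reason, our results do not quantify the error at the finite parameter values of [13]. All statements concern the geometrically linear model. We do not prove the nonlinear analog of Theorem 1.3.

### 1.3 Outline of the paper

Section 2 constructs rounded origami. Section 3 uses it to absorb slack in the presence of curvature, and proves Theorem 1.3. Section 4 builds optimal wrinkles whose errors take the form of slack on a small set. Sections 5 and 6 prove Theorems 1.1 and 1.2.

### 1.4 Notation

We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. Constants depend only on the fixed data of the statement being proved. Matrix norms are Frobenius norms, and $(f)_B$ is the mean of $f$ over $B$.

## 2 Rounded origami

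This section removes almost all of a nearly constant, nearly flat deficit at a small cost in bending.

Let $U$ be open, $g$ continuous, and $\rho,\theta:U\to(0,\infty)$. We say that $(g,u,w)$ is *$(\Lambda,\epsilon)$-resolved* by $\rho$ and $\theta$ if the following conditions hold. The function $\rho$ is $\epsilon^2$-Lipschitz. For each $a\in U$, the disc $B_a=B(a,\rho(a)/\epsilon)$ lies in $U$. Finally, there are an affine function $L_a$ and a $\Lambda$-isotropic matrix $S_a$, with $\theta^2/2\le\operatorname{tr}S_a\le\theta^2$, such that on $B_a$

$$
|w-L_a|\le\epsilon\theta\rho,\qquad|D(x,y)-S_a[x-y]|\le\epsilon\theta^2\rho^2,\qquad[g]_{B_a}\le\epsilon\theta^2.\tag{2.1}
$$

Here and below, $\rho$ and $\theta$ are evaluated at $a$. The pairs $(u',w')$ that we construct will satisfy

$$
|w'-w|\lesssim\rho\theta,\qquad|\nabla w'-\nabla L_a|\lesssim\theta,\qquad|u'-u+(w'-w)\nabla L_a|\lesssim\rho\theta^2.\tag{2.2}
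$$

**Proposition 2.1.** *For each $\Lambda$ there is $\epsilon(\Lambda)>0$ with the following property. Let $(g,u,w)$ be $(\Lambda,\epsilon(\Lambda))$-resolved, let $J\ge1$, and let $d>0$ be small depending on $\Lambda,J$. There is a pair with $w'\in W^{2,\infty}_{\rm loc}(U)$ and $\mathcal D_g(u',w')=S'+R'$, where $S'$ is $C$-isotropic and $\sqrt{S'}$ is locally Lipschitz. Put $\kappa'=|\nabla^2w'|+|\nabla\sqrt{S'}|$. On each disc $B=B(a,\rho(a))$, we have (2.2) and*

$$
\begin{gathered}
|S'|\lesssim\theta^2,\qquad|R'|\lesssim[g]_{B_a},\qquad\kappa'\lesssim d^{-J}\theta/\rho,\\
\int_B\kappa'^2\lesssim\theta^2/d,\qquad|B\cap\{S'\ne0\}|\lesssim d^{2J}\rho^2.
\end{gathered}
$$

*All constants depend only on $\Lambda$ and $J$.*

### 2.1 Origami on a Voronoi diagram

We first construct piecewise affine maps with uniformly non-degenerate creases. Lifting circumcenters is an idea of Zalgaller [16]; see also the origami constructions in [6, 15]. The perturbation in Step 1 follows [2].

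**Lemma 2.2.** *Let $(g,u,w)$ be $(\Lambda,\epsilon)$-resolved, with $\epsilon$ small depending on $\Lambda$. There are a locally finite triangulation of $U$ and a pair $(u',w')$, with $w'$ affine on each triangle, such that on each $\frac12B_a$:*

1. *the triangles have diameter $\sim\rho$ and angles $\gtrsim1$;*
2. *the jump of $\nabla w'$ across every edge has size $\sim\theta$;*
3. *(2.2) holds, and $|\mathcal D_g(u',w')|\lesssim[g]_{B_a}$.*

*The constants depend only on $\Lambda$.*

*Proof.* By (2.1), for $a'\in\frac34B_a$ we have $S_{a'}-S_a=O(\epsilon\theta^2)$ and $\nabla L_{a'}-\nabla L_a=O(\epsilon\theta)$. Also $\rho(a')/\rho(a)=1+O(\epsilon)$.

*Step 1: choose a stable Delaunay triangulation.* Take a maximal subset of $U$ whose points satisfy $|a-a'|\ge\min\{\rho(a),\rho(a')\}$, and call its points *sites*. Fix a large constant $C_0(\Lambda)$. Move the sites one at a time, each by at most $\rho/10$, so that triples of diameter at most $2C_0\rho$ and quadruples of diameter at most $C_0\rho$ satisfy

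$$
|\det(1,x_i)_{i\le3}|\gtrsim\rho^2,\qquad|\det(1,x_i,S_a[x_i])_{i\le4}|\gtrsim\rho^4\theta^2.\tag{2.3}
$$

Here $a$ is the original position of the last site moved. This is possible because each site need only avoid thin neighborhoods of boundedly many lines and ellipses. The determinants are translation invariant, so (2.3) and their signs persist when $S_a$ is replaced by a neighboring matrix.

An $S_a$-disc which meets $\frac34B_a$ and contains no site has diameter $\lesssim\rho$. The Delaunay triangulation for the metric $S_a$ is therefore determined there by the signs in (2.3). These local triangulations agree on overlaps and triangulate $U$.

For each Delaunay edge $A_+A_-$, let $O_\pm$ be the circumcenters of the adjacent triangles. We call the union of the triangles $A_+O_+O_-$ and $A_-O_+O_-$ a *kite*. For a constant metric the kites tile, since these triangles subdivide the Voronoi cells. By (2.3), their shapes lie in a compact non-degenerate family.

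*Step 2: solve the constant-coefficient problem.* Write $(u',w')=(u+v-z\nabla L_a,w+z)$. Its two-point deficit is

$$
D'=D-2\Delta v\cdot\Delta x-(\Delta z)^2-2\Delta z\,\Delta(w-L_a).\tag{2.4}
$$

We seek vertex values with $D'=0$ on every edge. Suppose first that $w=L_a$ and $D=S_a[\Delta x]$. After rescaling and a linear change of variables, $D=|\Delta x|^2$ and the kites have size $\sim1$.

Set $(v,z)=0$ at the sites. At each circumcenter, set $v=0$ and let $z$ be the circumradius. Then $D'=0$ on the sides of every kite. Choose coordinates in which

$$
A_\pm=(0,\pm q),\qquad O_\pm=(q\sinh(\varphi\pm\psi),0),\qquad z(O_\pm)=q\cosh(\varphi\pm\psi),
$$

with $q,\psi>0$. We add one vertex $x$, with values $(v,z)$, and join it to the four corners. Put $c=x-v$. The four equations $D'=0$ read

$$
|c-V|^2-(z-z(V))^2=|v|^2,\qquad V\in\{A_\pm,O_\pm\}.
$$

Their differences are three independent linear equations for $(c,z)$. The solutions are

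$$
c=\Big(\frac{q\sinh\varphi}{\cosh\psi},0\Big),\qquad z=\frac{q\cosh\varphi}{\cosh\psi},\qquad|v|=q\tanh\psi.
$$

Thus $x$ may be any point of a circle about $c$. The center lies strictly between $O_-$ and $O_+$, with $|c-O_\pm|=z(O_\pm)\tanh\psi$. It follows that the circle is tangent to the four lines containing the sides of the kite. Any $x$ on the circle and off these lines divides the kite into four triangles.

The affine interpolants satisfy $2e(v)+\nabla z\otimes\nabla z=Id$. If $\nabla z$ did not jump across an interior edge of the kite, then $(v,z)$ would be affine on the two adjacent triangles. This would force $D'(A_+,A_-)=0$ or $D'(O_+,O_-)=0$. Both numbers are positive, so all four interior jumps are non-zero.

*Step 3: perturb.* At a circumcenter $O$, the three equations for $(v,z)$ have an invertible Jacobian, with rows proportional to $(O-A,z(O))$ for the three adjacent sites $A$. At a kite vertex, the four equations for $(c,z,v)$ have a surjective Jacobian because $v\ne0$. By (2.1) and (2.4), the true equations are continuous and uniformly $O(\epsilon)$-close to these. Brouwer's theorem gives true solutions within $O(\epsilon)$ of the model ones.

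Solve first at all circumcenters, each located using one nearby metric, and then in the kites one at a time. In each kite, choose $x$ a definite distance from the four side lines. If a triangle across a side has already been constructed, let $L'$ be its affine height function in the present normalization. Its slope along that side is $1+O(\epsilon)$. We keep $x$ a definite distance from the line $\{L'=z\}$ as well.

At most eight lines must be avoided. The jumps across the sides are then $\gtrsim1$, and so are the interior jumps, by compactness. Locally, the vertices are an $O(\epsilon)$ perturbation of those of a non-degenerate triangulation. We obtain a triangulation of $U$ satisfying 1 and 2.

*Step 4: interpolate.* Let $(u'',w')$ be the piecewise affine interpolant of the vertex values. Let $\Pi g$ be the field, constant on each triangle, whose tangential component has the same mean as that of $g$ on each edge. The edge equations say that

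$$
2e(u'')+\nabla w'\otimes\nabla w'=\Pi g.
$$

On a disc of radius $\sim\rho$ containing the triangles at a vertex $V$, write $g=2e(y_V)+R_V$ with $R_V$ continuous and nearly optimal. Then $|R_V|\lesssim[g]_{B_a}$. If $I$ denotes affine interpolation, we have

$$
g-\Pi g=2e(y_V-Iy_V)+R_V-\Pi R_V.
$$

Set $u'=u''+\sum_V\phi_V(y_V-Iy_V)$, where $\phi_V$ are the hat functions. On a triangle with vertices $V,V'$, the field $y=y_V-y_{V'}$ has $|e(y)|\lesssim[g]_{B_a}$. The inequalities of Korn and Morrey give $|y-Iy|\lesssim\rho[g]_{B_a}$. Since $\sum\nabla\phi_V=0$, we get $|\mathcal D_g(u',w')|\lesssim[g]_{B_a}$.

The first two bounds in (2.2) are clear, and the third holds at vertices. At any other point $x$, (1.3) and (2.4) give $|\Delta v\cdot\Delta x|\lesssim\rho^2\theta^2$ between $x$ and all vertices within $C\rho$. Using two vertices at distance $\sim\rho$ in transverse directions gives $|v(x)|\lesssim\rho\theta^2$. ∎

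### 2.2 Rounding the creases and releasing the vertices

Fix an even $f\in C^{1,1}(\mathbb R)$ with $f(y)=|y|$ for $|y|\ge1$, such that $f'$ is affine on $[0,\frac12]$ and $[\frac12,1]$ and $f'(\frac12)=(\sqrt{41}-1)/4$. Then

$$
\int_{-1}^1f'^2=2,\qquad|f''|\gtrsim1\ \text{ a.e. on }(-1,1).
$$

Near a crease, write $w=L+q|y|$, where $L$ is affine and $y$ is the signed distance to the crease. Its *rounding of half-width $\lambda$* is given by

$$
z=q\lambda f(y/\lambda)-q|y|,\qquad v=-z\nabla L-\frac{q^2}2\nabla y\int_{-\lambda}^y\big(f'(t/\lambda)^2-1\big)\,dt.\tag{2.5}
$$

Both fields vanish for $|y|\ge\lambda$. Moreover $w+z\in C^{1,1}$, and

$$
\nabla w\otimes\nabla w=2e(v)+\nabla(w+z)\otimes\nabla(w+z).
$$

The next lemma joins these roundings at a vertex. The slack it creates vanishes at a controlled rate, as for the adapted short maps of [4].

**Lemma 2.3.** *Fix $c_0>0$. Let $w$ be continuous on $\mathbb R^2$ and linear on each of finitely many sectors at the origin, with angles in $[c_0,\pi-c_0]$. Suppose that $|\nabla w|\le1/c_0$ and that all jumps of $\nabla w$ have size at least $c_0$. Assign half-widths $\lambda_i\in[c_0,1/c_0]$ to the creases, and write $\mathcal K(\nabla w\otimes\nabla w)=m\delta_0$.*

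*If $|m|$ is small depending on $c_0$, there are a smooth domain $Z\subset B(0,C)$ and a pair $(v,\hat w)$ such that $(v,\hat w-w)$ is given by the roundings (2.5) outside $B(0,C)$, and*

$$
\nabla w\otimes\nabla w=2e(v)+\nabla\hat w\otimes\nabla\hat w+S+R.
$$

*The fields $S,R$ vanish off $Z$. With $t=\operatorname{dist}(\cdot,\mathbb R^2\setminus Z)$,*

$$
\begin{gathered}
|v|+|\hat w-w|+|\nabla\hat w|+|\nabla^2\hat w|\lesssim1,\qquad S\sim t^2Id,\qquad|\nabla S|\lesssim t,\\
|R|+|\mathcal K(\nabla\hat w\otimes\nabla\hat w+S)|\lesssim|m|.
\end{gathered}
$$

*The constants depend only on $c_0$.*

*Proof.* The admissible data form a compact set. We assume $m=0$ until Step 6, and compute deficits with $g=0$.

*Step 1: describe the cone.* There is a continuous piecewise linear $u$ with $2e(u)+\nabla w\otimes\nabla w=0$. On $\mathbb R^2\times\mathbb R^2\times\mathbb R$, consider the quadratic form

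$$
Q(x,u,w)=2u\cdot x+w^2
$$

and its bilinear form $\langle\cdot,\cdot\rangle$. Put $P(x)=(x,u(x),w(x))$. Then $Q(P)=0$ and

$$
D(x,y)=-Q(P(x)-P(y))=2\langle P(x),P(y)\rangle\ge0.
$$

The substitution $(u,w)\mapsto(u+w\xi-\frac12(\xi\cdot x)\xi,\ w-\xi\cdot x)$ preserves $Q$, as does adding a skew linear map to $u$. We may therefore normalize $u=w=0$ on any one sector.

Let $\tau_i$ be the unit vectors along the creases, in cyclic order, and let $T_i=P(\tau_i)$. Then $\langle T_i,T_j\rangle=0$ for equal or adjacent indices. By (1.3), $D(x,y)>0$ whenever the segment from $x$ to $y$ crosses a crease transversally. In particular there are at least four creases, since with three we would have $D\equiv0$.

Call two indices *separated* if they are neither equal nor adjacent. We claim that

$$
\langle T_i,T_j\rangle\gtrsim1\quad\text{for separated }i,j.\tag{2.6}
$$

By compactness it suffices to prove positivity. If $\tau_j\ne-\tau_i$, the segment between them crosses a crease. Suppose $\tau_j=-\tau_i$ and $\langle T_i,T_j\rangle=0$. Then $Q(T_i+T_j)=0$, so $T_i+T_j=(0,\zeta,0)$ for some $\zeta$. The two non-negative functions $\langle T_i,P(x)\rangle$ and $\langle T_j,P(x)\rangle$ sum to $\zeta\cdot x$, so both vanish identically. This is false for $x$ just beyond crease $i+1$.

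*Step 2: choose $Z$.* Let $F_i$ be the sector between creases $i$ and $i+1$. Remove from it the strips of half-widths $\lambda_i,\lambda_{i+1}$ about its two bounding lines. What remains is a sector $F_i'$ with corner $A_i$. At this corner, use as coordinates the signed distances $x_1,x_2$ to the lines bounding $F_i'$, taken negative on $F_i'$. Strip $i$ is then $0\le x_1\le2\lambda_i$.

We join $A_{i-1}$ to $A_i$ by a smooth arc in strip $i$. It is a graph $s=\sigma_i(y)$, $|y|\le\lambda_i$, where $s=x\cdot\tau_i$. Fix a large $M_0$, and call the parts with $|y|>\lambda_i-1/M_0$ the *ends* of the arc. We require that:

- $\sigma_i\ge M_0$ away from the ends;
- near each of its corners, the arc follows that corner's line $x_1+x_2=0$;
- apart from the opposite end, the arc lies in that corner's half-plane $x_1+x_2\le0$.

Each half-plane has the form $s\ge$ an affine function of $y$, so these conditions are compatible for large $M_0$. The arcs can be chosen to depend continuously on the data.

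Within $F_i$, the parts of the two strips beyond their arcs lie in $\{x_1\ge0\ge x_1+x_2\}$ and $\{x_2\ge0\ge x_1+x_2\}$. They meet only at $A_i$. Hence the arcs bound a smooth domain $Z$ containing the origin.

Outside $Z$, define $\tilde P=P+Y$, where $Y=(0,v,z)$ is given by (2.5) in the strips and vanishes on the $F_i'$. This map is $C^{1,1}$, piecewise polynomial, and has zero deficit. On arc $i$,

$$
\langle T_i,Y\rangle=0,\qquad|x|\gtrsim1,\qquad|Y|\lesssim\min\{1,|x|/M_0\},\tag{2.7}
$$

and $|Y|\lesssim1/M_0$ on the ends. These constants are independent of $M_0$.

*Step 3: show that the boundary data are strictly short.* Let $D$ now refer to $\tilde P$. We claim that, once $M_0$ is fixed large enough,

$$
D(x,x')\gtrsim|x-x'|^4\quad\text{for }x,x'\in\partial Z.\tag{2.8}
$$

For two points of one arc, $D$ equals $(\Delta y)^2$ times the variance of $qf'(y/\lambda_i)$ between them. The bound on $f''$ gives (2.8).

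Next, let $x$ and $x'$ lie on arcs $i$ and $i+1$, with neither in the end opposite to $A_i$. Normalize $u=w=0$ on $F_i$. On the two strips, $\tilde P$ has components

$$
w=f_\nu(x_\nu),\qquad u=-\tfrac12I_\nu(x_\nu)\nabla x_\nu,\qquad I_\nu(s)=\int_0^sf_\nu'^2\qquad(\nu=1,2).\tag{2.9}
$$

Since $x_2\le-x_1$ and $x_1'\le-x_2'$,

$$
\begin{aligned}
D(x,x')&=(x_1-x_1')I_1(x_1)+(x_2'-x_2)I_2(x_2')-\big(f_1(x_1)-f_2(x_2')\big)^2\\
&\ge(x_1+x_2')^2\operatorname{Var}_{[-x_2',x_1]}(F').
\end{aligned}
$$

Here $F(s)=f_1(s)$ for $s\ge0$ and $F(s)=f_2(-s)$ for $s\le0$. On this interval $F'$ has boundedly many affine pieces, with slopes bounded away from zero. Thus $D\gtrsim(x_1+x_2')^4\gtrsim|x-x'|^4$.

For the remaining cases, let $x'$ lie on arc $l$. It is a non-negative combination of $\tau_l$ and a neighboring direction, with a coefficient $\gtrsim|x'|$ on $\tau_l$ and a bounded coefficient on the neighbor. By (2.6) and (2.7),

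$$
\langle T_j,\tilde P(x')\rangle\gtrsim|x'|\quad\text{if }j,l\text{ are separated}.
$$

This product is zero for $j=l$, and it is non-negative for $j=l\pm1$ by (2.9). Also, (2.7) gives $|Q(\tilde P)|\lesssim|Y|$ on $\partial Z$. Expanding $D$, we find

$$
D(x,x')\ge2\langle P(x),\tilde P(x')\rangle-C|Y(x)||x'|-C|Y(x')|.
$$

In each remaining case, $P(x)$ is a non-negative combination of two of the $T_j$, and an index separated from $l$ has a coefficient $c\gtrsim1$ with $|Y(x)|\lesssim c/M_0$. Indeed, if $x$ lies on an arc separated from $l$, use the index of that arc. Otherwise, after possibly exchanging the points, $x$ lies in the far end of arc $l\pm1$, and we use $l\pm2$. It follows that $D\ge(C^{-1}-C/M_0)c|x'|$. Fixing $M_0$ large proves (2.8).

*Step 4: create slack in a collar.* Parametrize $\partial Z$ by arclength $s$, with inward normal $n$. Let $P_0(s)$ and $P_1(s)$ be the values of $\tilde P$ and $\partial_n\tilde P$ there.

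Differentiating $\langle\partial_i\tilde P,\partial_j\tilde P\rangle=0$ and permuting indices gives $\langle\partial_i\tilde P,\partial_{jl}\tilde P\rangle=0$ on each polynomial piece. So $\langle\partial_i\tilde P(x),\partial_j\tilde P(x')\rangle$ vanishes on the diagonal, and its derivatives are $O(|x-x'|)$. For $V,W\in\{P_0',P_1\}$, it follows that

$$
\langle V(s),W(s')\rangle=O(|s-s'|^2),\quad\text{with first derivatives }O(|s-s'|).\tag{2.10}
$$

For $t>0$ and $r=Mt$, define

$$
\bar P(t,s)=\frac12\int_{-1}^1(P_0+tP_1)(s+r\zeta)\,d\zeta.
$$

Its derivatives are

$$
\begin{aligned}
\partial_s\bar P&=\frac{P_0(s+r)-P_0(s-r)}{2r}+\frac{P_1(s+r)-P_1(s-r)}{2M},\\
\partial_t\bar P&=\frac M2\int_{-1}^1\zeta P_0'(s+r\zeta)\,d\zeta+\frac{P_1(s+r)+P_1(s-r)}2.
\end{aligned}
$$

They are Lipschitz and equal $P_0'$ and $P_1$ at $t=0$. By (2.8) and (2.10),

$$
Q(\partial_s\bar P)\le-C^{-1}r^2+Cr^2/M.
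$$

Fix $M$ so that $-Q(\partial_s\bar P)\gtrsim t^2$. By (2.10), all products of the two derivatives are $O(t^2)$, with gradients $O(t)$.

Now put $\hat P=\bar P-M't^3(0,n(s),0)$. This changes $Q(\partial_t\bar P)$ by $-6M't^2+O(M't^3)$, and the other products by $O(M't^3)$. Take $M'$ large and then $t$ small. The matrix $-\langle\partial_i\hat P,\partial_j\hat P\rangle$ is then comparable to $t^2Id$, with gradient $O(t)$.

The $x$-component of $\hat P$ is a $C^{1,1}$ diffeomorphism onto an inner collar of $\partial Z$. Composing with its inverse extends $\tilde P$ to a $C^{1,1}$ graph over that collar, whose deficit obeys the bounds claimed for $S$.

*Step 5: fill the interior.* Let $t_0$ be the width of the collar. Let $A$ be the part of $Z$ at distance between $t_1$ and $2t_1$ from $\partial Z$, where $t_1\ll t_0$ is fixed. Then $D(x,x')\gtrsim|x-x'|^2$ on $A\times A$. For $|x-x'|\ge t_0/4$, this follows from (2.8) and continuity when $t_1$ is small. For closer points it follows from (1.3), since the segment stays where the deficit is non-negative and begins where it is $\gtrsim t_1^2$.

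We use Minty's change of variables [10]: $X=x-u/2$ and $\Psi=(x+u/2,w)$. Since

$$
|\Delta\Psi|^2-|\Delta X|^2=-D,
$$

$\Psi$ is a function of $X$ on $X(A)$, with Lipschitz constant less than one. By Kirszbraun's theorem it extends to $\mathbb R^2$ with the same constant. The map $X\mapsto x=\frac12(X+(\Psi_1,\Psi_2))$ is then bi-Lipschitz onto $\mathbb R^2$. Reversing the change of variables gives a Lipschitz extension from $A$ with deficit $\gtrsim Id$.

Mollification preserves this lower bound, by convexity, and converges in $C^1$ on compact subsets of the interior of $A$. Mollify at a small fixed scale and join the result to the collar by a cutoff in $A$. This proves the lemma for $m=0$.

*Step 6: allow a small curvature.* Write $w=r\phi(\vartheta)$ in polar coordinates, so that $m=\frac12\int_0^{2\pi}(\phi^2-\phi'^2)$. Set $u=r(\phi_1e_r+\phi_2e_\vartheta)$, where

$$
2\phi_1=m/\pi-\phi^2,\qquad2\phi_2'=\phi^2-\phi'^2-m/\pi,\qquad\phi_2(0)=0.
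$$

Then $2e(u)+\nabla w\otimes\nabla w=\frac m\pi e_r\otimes e_r$. Use a cutoff to split this field as $g+R$, where $g$ is smooth and $R$ is supported in a small fixed disc compactly contained in $Z$. We have $|g|+|R|+|\mathcal K(g)|\lesssim|m|$. Repeat the construction, computing deficits with this $g$.

On discs of a fixed radius centered on $\partial Z$, we can write $g=2e(y)$. Replacing $u$ by $u-y$ there restores the flat setting. This proves (2.8) for nearby points and lets us carry out Step 4. The choice of $y$ is immaterial, since that step commutes with adding a rigid motion to $u$.

For points a fixed distance apart, (2.8) persists by continuity, because data with small $m$ are close to data with $m=0$. Finally, the strict inequalities in Step 5 change by only $O(m)|x-x'|^2$. We obtain a pair $(u+v,\hat w)$ with $\mathcal D_g(u+v,\hat w)=S$, as required. ∎

*Proof of Proposition 2.1.* Apply Lemma 2.2. The curvature of $\nabla w'\otimes\nabla w'$ consists of point masses at the vertices. Testing its third conclusion against a bump function of radius $\sim\rho$ shows that these masses are $\lesssim[g]_{B_a}\le\epsilon\theta^2$.

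Round each edge with half-width $d$ times its length. At each vertex, subtract an affine function, rescale lengths by $d\rho$ and slopes by $\theta$, and apply Lemma 2.3. For small $d$, the vertex discs are disjoint, and the strips are disjoint outside them. In each $B(a,\rho)$ we get $\kappa'\lesssim\theta/(d\rho)$ on an area $\lesssim d\rho^2$, and $\kappa'=0$ elsewhere. The slack occupies an area $\lesssim d^2\rho^2$. This proves the case $J=1$.

For $J>1$, consider one rescaled patch $Z$. Given any $\epsilon'>0$, the triple $(\nabla\hat w\otimes\nabla\hat w+S,0,\hat w)$ is $(C,\epsilon')$-resolved on $Z$ by $\theta_Z=\sqrt{\operatorname{tr}S}\sim t$ and $\rho_Z=c(\epsilon')t$. This follows from Lemma 2.3, (1.2) and (1.3).

Apply the case $J-1$ to this triple, with the same $d$. Since $\theta_Z/\rho_Z\lesssim1$, summing over a Whitney cover gives

$$
\kappa'\lesssim d^{1-J},\qquad\int_Z\kappa'^2\lesssim1/d,\qquad|Z\cap\{S'\ne0\}|\lesssim d^{2J-2}.
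$$

The additional error is $\lesssim|m|$, and $|S'|\lesssim t^2$. By (2.2), the perturbation extends by zero across $\partial Z$. Scaling back multiplies $\kappa'$ by $\theta/(d\rho)$, its square integral by $\theta^2$, and areas by $d^2\rho^2$. This gives the case $J$. ∎

## 3 Absorbing slack in the presence of curvature

Proposition 2.1 leaves an error governed by the curvature of $g$. We remove it by iteration. As in Nash's scheme [11], each stage holds back some slack to dominate the error that it creates.

**Proposition 3.1.** *For each $\Lambda$ there is $\epsilon_*(\Lambda)>0$ with the following property. Fix $\sigma>0$ and $N\ge1$, and let $\kappa$ be large depending on $\Lambda,\sigma,N$. Let $g$ be continuous on $\mathbb R^2$, and suppose $\mathcal D_g(u,w)=S+R$, where $S$ is $\Lambda$-isotropic and*

$$
\operatorname{tr}S\le\Lambda,\qquad|R|\le\epsilon_*\operatorname{tr}S,\qquad|\nabla^2w|+|\nabla\sqrt S|\le\kappa,\qquad|\mathcal K(g)|\le\kappa^N.
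$$

*Put $U=\{S\ne0\}$ and $\mathcal I(F)=\int_UFe^{-|x|}dx$. There is a pair $(u',w')$, equal to $(u,w)$ off $U$ and with $w'\in W^{2,\infty}_{\rm loc}(\mathbb R^2)$, whose deficit vanishes a.e. off $U$ and which satisfies*

$$
\begin{gathered}
\mathcal I\big(|\mathcal D_g(u',w')|^2\big)\lesssim\kappa^{-N},\qquad\mathcal I\big(|\nabla^2w'|^2\big)\lesssim\kappa^\sigma\,\mathcal I\big(\kappa^2+|\mathcal K(g)|\big),\\
\kappa|w'-w|+|\nabla w'-\nabla w|\lesssim1,\qquad\kappa|u'-u|\lesssim1+|\nabla w|.
\end{gathered}
$$

*The constants depend only on $\Lambda,\sigma,N$.*

*Proof.* Take $\epsilon_*(\Lambda)=c\,\epsilon(\Lambda)^5$ with a small absolute constant $c$. Fix an integer $n\ge4N/\sigma$, and set

$$
d=\kappa^{-\sigma/(4n)},\qquad\delta=d^{2n}=\kappa^{-\sigma/2},\qquad\mathcal B=\mathcal I\big(\kappa^2+|\mathcal K(g)|/\delta\big).
$$

Starting from the given pair, we construct $(u_j,w_j)$ on $U$ for $j\le n$. Its deficit will be $S_j+R_j$, where $S_j$ is $\Lambda_j$-isotropic and $\Lambda_j$ is independent of $\kappa$. With $\theta_j=\sqrt{\operatorname{tr}S_j}$ and $\kappa_j=|\nabla^2w_j|+|\nabla\sqrt{S_j}|$, we require

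$$
\begin{gathered}
|R_j|\le\epsilon_*(\Lambda_j)\theta_j^2,\qquad\delta^j\theta_0^2\lesssim\theta_j^2\lesssim\theta_0^2,\qquad\kappa_j\lesssim d^{-C}\kappa,\\
\mathcal I(\kappa_j^2)\lesssim d^{-2j}\mathcal B,\qquad\mathcal I(\theta_j^2)\lesssim(\delta/d)^j.
\end{gathered}\tag{3.1}
$$

These hold for $j=0$. Note that $\theta_0$ is $\kappa$-Lipschitz. Assume (3.1) for some $j<n$.

*Step 1: choose the scale.* We use a stopping rule in the spirit of [1]. Let $\eta>0$ be a small constant, to be fixed below, and put

$$
H=\kappa_j^2+\kappa^2+|\mathcal K(g)|/\delta.
$$

Call a disc $B\subset U$ *heavy* if $\int_BH\ge\eta^2(\theta_j)_B^2$. Let $r(x)$ be the least radius for which $B(x,r(x))$ contains a heavy disc. The function $r$ is $1$-Lipschitz.

For small $\eta$, the disc $B(x,\theta_0(x)/2\kappa)$ is heavy. By the pointwise bounds in (3.1), every heavy disc inside it has radius $\gtrsim_\eta d^C\theta_0(x)/\kappa$. Hence

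$$
d^C\theta_0/\kappa\lesssim_\eta r\le\theta_0/2\kappa.\tag{3.2}
$$

Write $B^x=B(x,r(x))$ and $\bar\theta(x)=(\theta_j)_{B^x}$. Then

$$
\eta^{-2}\int_{B^x}H\le\bar\theta(x)^2\lesssim_\eta\log(1/d)\int_{B^x}H.\tag{3.3}
$$

The first inequality follows from the minimality of $r$. For the second, take a heavy disc $B\subset B^x$. Applying Poincaré's inequality on the dyadic scales between the two discs shows that the means of $\theta_j$ on them differ by at most $C_\eta\sqrt{\log(1/d)}\,\|\nabla\theta_j\|_{L^2(B^x)}$.

Differentiating the mean gives

$$
|\nabla\bar\theta|\lesssim(|\nabla\theta_j|)_{B^x}\lesssim\eta\bar\theta/r.\tag{3.4}
$$

If $y\in B^x$, then $\theta_0(x)\sim\theta_0(y)$ and $r(x)\ge|x-y|$. So (3.2) and Fubini's theorem give, for $F\ge0$,

$$
\mathcal I\big(x\mapsto(F)_{B^x}\big)\lesssim_\eta\log(1/d)\,\mathcal I(F).\tag{3.5}
$$

*Step 2: insert rounded origami.* Set $g'=g-\delta\bar\theta^2Id$, $\epsilon=\epsilon(\Lambda_j)$ and $\rho=\epsilon^2r$. We claim that $(g',u_j,w_j)$ is $(\Lambda_j,\epsilon)$-resolved by $\rho$ and $\bar\theta$.

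Let $L_a$ have the same mean and mean gradient as $w_j$ on $B^a$. Let $S_a$ be the square of the mean of $\sqrt{S_j}$ there. This matrix is $\Lambda_j$-isotropic, with trace between $(1-C\eta)\bar\theta^2$ and $\bar\theta^2$. By (3.3) and the Sobolev and trace inequalities, $|w_j-L_a|\le C\eta r\bar\theta$ on $B^a$, and on every segment in $B_a$

$$
\int\big(|\nabla w_j-\nabla L_a|^2+|\sqrt{S_j}-\sqrt{S_a}|^2\big)\,ds\le C\eta^2r\bar\theta^2.
$$

From (1.2), (1.3) and (3.4), we obtain

$$
|D(x,y)-S_a[x-y]|\le C\big(\eta+\epsilon_*(\Lambda_j)+\delta\big)r^2\bar\theta^2,\qquad[g']_{B_a}\le C\eta\delta\bar\theta^2.
$$

These constants are absolute. Our choice of $\epsilon_*$ gives (2.1) when $\eta$ and $\delta$ are small.

Apply Proposition 2.1 with $J=n$ to get $(u_{j+1},w_{j+1})$. Its deficit with respect to $g$ is $S_{j+1}+R_{j+1}$, where

$$
S_{j+1}=S'+\delta\bar\theta^2Id,\qquad|R_{j+1}|\le C\eta\delta\bar\theta^2\le C\eta\theta_{j+1}^2.
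$$

Neither this $C$ nor the isotropy constant $\Lambda_{j+1}$ depends on $\eta$. We now fix $\eta$ so that also $C\eta\le\epsilon_*(\Lambda_{j+1})$. The pointwise bounds in (3.1) follow. By (3.3)–(3.5),

$$
\begin{aligned}
\mathcal I(\kappa_{j+1}^2)&\lesssim d^{-1}\mathcal I(\bar\theta^2/r^2)\lesssim d^{-1}\log^2(1/d)\,\mathcal I(H),\\
\mathcal I(\theta_{j+1}^2)&\lesssim\delta\,\mathcal I(\bar\theta^2)\lesssim\delta\log(1/d)\,\mathcal I(\theta_j^2).
\end{aligned}
$$

This closes the induction.

*Step 3: conclude.* By (2.2), (3.2) and induction,

$$
|w_n-w|\lesssim\theta_0^2/\kappa,\qquad|\nabla w_n-\nabla w|\lesssim\theta_0,\qquad|u_n-u|\lesssim(1+|\nabla w|)\theta_0^2/\kappa.
$$

Since $\theta_0\le\kappa\operatorname{dist}(\cdot,\partial U)$, the perturbation extends by zero. The final deficit has square $\lesssim\theta_n^4\lesssim\theta_n^2$. As $(\delta/d)^n\le\kappa^{-N}$ and $d^{-2n}/\delta=\kappa^\sigma$, the result follows from (3.1). ∎

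*Proof of Theorem 1.3.* Approximate $(u_0,w_0)$ in $C^1(\overline\Omega)$ by a smooth pair with $w_0$ compactly supported, and subtract a small multiple of $x$ from $u_0$. At the cost of a change smaller than $r/2$, we may assume that $S=\mathcal D_0(u_0,w_0)$ is positive definite on $\overline\Omega$. Extend $S|_\Omega$ to a smooth positive definite field equal to $Id$ outside a compact set.

Apply Proposition 3.1 to $g=2e(u_0)+\nabla w_0\otimes\nabla w_0+S$, which vanishes on $\Omega$. Take $\sigma=1$, $\kappa=h^{-(2-\beta)/3}$ and $N$ large. The energy is $\lesssim\kappa^{-N}+h^2\kappa^3\lesssim h^\beta$, and the displacements change by $O(1/\kappa)$. A final mollification makes them smooth. ∎

## 4 Herringbones with concentrated slack

This section constructs wrinkles with the optimal bending and substrate energies and almost no stretching.

**Proposition 4.1.** *Let $\mu$ be a continuous positive definite field on $\mathbb R^2$, equal to $Id$ outside a compact set, with $\mathcal K(\mu)\in L^1$. Fix $N\ge1$. There are $(v_\ell,w_\ell)\in W^{1,2}(\Omega)\times W^{2,2}(\Omega)$ such that, as $\ell\to0$,*

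$$
\begin{gathered}
\int_\Omega|\mathcal D_\mu(v_\ell,w_\ell)|^2\lesssim\ell^N,\qquad\nabla w_\ell\otimes\nabla w_\ell\overset*\rightharpoonup\mu\ \text{ in }L^\infty(\Omega),\\
\ell^2\int_\Omega|\nabla^2w_\ell|^2\to\int_\Omega\operatorname{tr}\mu,\qquad\ell^{-2}\int_\Omega w_\ell^2\to\int_\Omega\operatorname{tr}\mu.
\end{gathered}
$$

Proposition 3.1 multiplies bending by $\kappa^\sigma$, so we can afford to use it only on a small set. The next three lemmas move the errors into slack on a set of area $O(\omega)$, where

$$
\omega=\ell^{1/120}.
$$

Fix a radial mollifier $\varrho_\lambda$ supported in $B(0,\lambda)$. The equation $-\frac12(\partial_{11}+\partial_{22})G_\lambda=\delta_0-\varrho_\lambda$ has a compactly supported solution $G_\lambda=G_1(\cdot/\lambda)$. Comparing curvatures gives

$$
g\simeq g*\varrho_\lambda+\big(G_\lambda*\mathcal K(g)\big)Id,\qquad\|G_\lambda\|_{L^1}\lesssim\lambda^2,\quad\|G_\lambda\|_{L^2}\lesssim\lambda.\tag{4.1}
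$$

In particular, we may replace $\mu$ by $\mu_1=\mu*\varrho_{\ell^N}$, at the cost of an $L^2$ error $O(\ell^N)$ in the deficit. The functions $K_1=\mathcal K(\mu_1)$ are bounded in $L^1$, equi-integrable, and $O(\ell^{-2N})$.

### 4.1 Setting aside concentrated curvature

**Lemma 4.2.** *Fix $\epsilon_*>0$. We can write $\mu_1\simeq\bar\mu+S^\sharp+R^\sharp+X^\sharp$, where:*

1. *$\bar\mu\to\mu$ uniformly, and $|\nabla^i\bar\mu|\lesssim_i\omega^{-21i}$;*
2. *$S^\sharp$ is a non-negative multiple of $Id$, tends uniformly to zero, vanishes off a set of area $o(\omega)$, and satisfies $|\nabla\sqrt{S^\sharp}|\lesssim\omega^{-1/2}$;*
3. *$|R^\sharp|\le\epsilon_*\operatorname{tr}S^\sharp$;*
4. *$X^\sharp$ is continuous, $|X^\sharp|\lesssim\omega^{41}$, and $|\mathcal K(X^\sharp)|\lesssim1/\omega$.*

*Proof.* Let $O$ be the open set where the maximal function of $K_1$ exceeds $1/\omega$. The weak $L^1$ inequality and equi-integrability give

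$$
|O|\lesssim\omega\int_{\{|K_1|>1/(2\omega)\}}|K_1|=o(\omega).
$$

On each Whitney square $q$ of $O$, the mean of $|K_1|$ is $\lesssim1/\omega$. Its $L^2(q)$-projection $\pi_q$ onto affine functions is therefore $O(1/\omega)$. The embedding $W^{2,1}(q)\subset L^\infty(q)$ gives

$$
\Big|\int_q(K_1-\pi_q)\varphi\Big|\lesssim\frac{|q|}\omega\|\nabla^2\varphi\|_{L^1(q)}\quad\text{for all smooth }\varphi.
$$

By Hahn–Banach, $(K_1-\pi_q)1_q$ is the curvature of a field supported in $q$ and bounded by $C|q|/\omega$. Let $R^\sharp$ be the sum of these fields.

Let $t$ be a regularized distance to $\mathbb R^2\setminus O$, so that $|\nabla t|+|\nabla^2(t^2)|\lesssim1$. Set $S^\sharp=C_*\omega^{-1}t^2Id$, with $C_*$ large enough for 3. Since $t^2\lesssim|O|$, 2 holds.

The field $\mu_2=\mu_1-S^\sharp-R^\sharp$ converges uniformly to $\mu$ and has curvature $O(1/\omega)$. Apply (4.1) to $\mu_2$ with $\lambda=\omega^{21}$. ∎

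### 4.2 The initial herringbone

We use twinned wrinkles and in-plane shear, as in [7, 12]. The walls are arranged to carry slack.

**Lemma 4.3.** *There is a smooth $w_0$, with $|\nabla^iw_0|\lesssim_i\ell^{1-i}$, that has the three limits stated in Proposition 4.1 and satisfies*

$$
\mu_1\simeq\nabla w_0\otimes\nabla w_0+S_0+R^\sharp+X_0,\qquad|X_0|+\ell^2|\mathcal K(X_0)|\lesssim\omega^{40}.
$$

*Here $X_0$ is continuous, $S_0\ge S^\sharp$, and $|\nabla\sqrt{S_0}|\lesssim1/\ell$. For small $\ell$, the trace and isotropy constant of $S_0$ are bounded in terms of $\mu$ alone. The sets $\{S_0\ne0\}$ and $\{\ell|\partial_{22}w_0|\le2\omega\}$ have area $O(\omega)$ in every unit square.*

*Proof.* The vectors

$$
\xi_\pm=\bar\mu_{22}^{-1/2}\big(\bar\mu_{12}\pm\sqrt{\det\bar\mu},\ \bar\mu_{22}\big)
$$

satisfy $\xi_\pm\otimes\xi_\pm=\bar\mu\pm(e_1\otimes c+c\otimes e_1)$ for a vector field $c$ with $|\nabla^ic|\lesssim\omega^{-21i}$.

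Let $r=\omega^{70}$. Choose smooth functions $\zeta$ and $\varsigma$ with $i$th derivatives $O(\omega^{-i})$, as follows. The function $\zeta$ is $1$-periodic with values in $[0,1]$. It vanishes within $\omega$ of the integers and equals one beyond $2\omega$. The function $\varsigma$ is odd and $2$-periodic, with $|\varsigma|\le1$ and $\varsigma=(-1)^j$ on $[j+\omega,j+1-\omega]$. We evaluate both at $x_1/r$.

Put $F=\bar\mu+\varsigma(e_1\otimes c+c\otimes e_1)$. If $\Sigma$ is a periodic primitive of $\varsigma$, the displacement $r\Sigma(x_1/r)c$ shows that $\bar\mu\simeq F+O(\omega^{49})$. Also $(1-\zeta^2)e_1\otimes e_1\simeq0$. Writing $\xi=\xi_{(-1)^j}$ on the strip $jr\le x_1<(j+1)r$, we get

$$
\bar\mu\simeq\zeta^2\xi\otimes\xi+(1-\zeta^2)(F+e_1\otimes e_1)+O(\omega^{49}).
$$

Since $F\ge0$ and $F_{22}=\bar\mu_{22}$, the matrix $F+e_1\otimes e_1$ is uniformly positive definite. Set $S_0=S^\sharp+(1-\zeta^2)(F+e_1\otimes e_1)$. The bound on $\nabla\sqrt{S_0}$ follows from the elementary inequality

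$$
|\nabla\psi|^2\le2\psi\|\nabla^2\psi\|_\infty\quad\text{for }\psi\ge0\text{ on }\mathbb R^2.\tag{4.2}
$$

On strip $j$, let $\nu=\xi/|\xi|$ and $a=\zeta|\xi|$, and define

$$
\begin{gathered}
\Phi(x)=\int_0^{x_2}\nu_2(jr,y)\,dy+(x_1-jr)\nu_1(jr,x_2),\\
w_0=\sqrt2\,\ell a\cos(\Phi/\ell),\qquad v_0=\tfrac14\ell a^2\sin(2\Phi/\ell)\nabla\Phi.
\end{gathered}
$$

Both $w_0$ and $v_0$ vanish near the edges of the strips. We have $\nabla\Phi=\nu+O(\omega^{49})$ and $\ell/(\omega r)=\omega^{49}$. Therefore

$$
2e(v_0)+\nabla w_0\otimes\nabla w_0=\zeta^2\xi\otimes\xi+O(\omega^{49}).
$$

Each derivative of the two $O(\omega^{49})$ remainders in the deficit costs at most $C/\ell$. Together with $X^\sharp$, they form $X_0$.

Up to $O(\omega^{49})$, we have $\nabla w_0=-\sqrt2a\sin(\Phi/\ell)\nu$ and $\ell\nabla^2w_0=-\sqrt2a\cos(\Phi/\ell)\nu\otimes\nu$. Since $\partial_2\Phi\sim1$, averaging first in $x_2$ and then across the strips gives the three limits. Where $\zeta=1$, the inequality $\ell|\partial_{22}w_0|\le2\omega$ forces $|\cos(\Phi/\ell)|\lesssim\omega$. This gives the last area bound. ∎

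### 4.3 Moving the error into thin stripes

By (1.1), a small change $z$ of a curved profile changes the metric by $-2z\nabla^2w$. We use this term to move slack across the wrinkles. The repeated integration by parts is similar to that in [3].

**Lemma 4.4.** *For each fixed $j$ and all small $\ell$, there are a smooth $w_j$ and continuous $S_j\ge S_0$ and $X_j$ such that*

$$
\begin{gathered}
\mu_1\simeq\nabla w_j\otimes\nabla w_j+S_j+R^\sharp+X_j,\qquad|X_j|\le\omega^{30+8j},\qquad\ell^2|\mathcal K(X_j)|\lesssim\omega^{40},\\
|\nabla^i(w_j-w_0)|\lesssim\omega^{20}\ell^{1-i}\quad(i\le2),\qquad|\nabla\sqrt{S_j}|\lesssim1/\ell.
\end{gathered}
$$

*The field $S_j-S_0$ is $4$-isotropic and tends uniformly to zero. The set $\{S_j\ne0\}$ has area $O(\omega)$ in every unit square.*

*Proof.* Rescale lengths and heights by $\ell$, so that $\ell=1$ in the estimates. Put $s_j=\omega^{4j}$. We argue by induction, including the bounds $|\nabla^{2+i}w_j|\lesssim_is_j^{-i}$. Lemma 4.3 gives the case $j=0$.

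Let $\chi$ be a smooth function of $\partial_{22}w_0/\omega$ with values in $[0,1]$, equal to zero where $|\partial_{22}w_0|\le\omega$ and to one where $|\partial_{22}w_0|\ge2\omega$. Let $\phi\ge0$ be $1$-periodic with mean one, supported on a fraction $\omega$ of each period, with $|\phi^{(i)}|\lesssim\omega^{-1-i}$.

Given stage $j$, put $\lambda=\omega s_j$ and $r=\omega^3s_j$. Constant fields are $\simeq0$, so (4.1) gives $X_j\simeq\Theta+X'$, where

$$
\Theta=X_j*\varrho_\lambda+2\omega^{30}s_j^2Id,\qquad|X'|\lesssim\omega^{34}s_{j+1}^2,\qquad|\mathcal K(X')|\lesssim\omega^{40}.
$$

The eigenvalues of $\Theta$ lie between $\omega^{30}s_j^2$ and $3\omega^{30}s_j^2$.

Consider smooth fields $F(x,t)$ that are $1$-periodic with mean zero in $t$ and vanish for $x\notin\operatorname{supp}\chi$. Say that $F$ has *size $M$* if $|\nabla_x^i\partial_t^{i'}F|\lesssim M\lambda^{-i}\omega^{-i'}$ for all $i,i'$. For a symmetric matrix field of size $M$, write

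$$
F=2z\nabla^2w_j+e_1\otimes c+c\otimes e_1,\qquad z=\frac{F_{22}}{2\partial_{22}w_j}.
$$

Since $|\partial_{22}w_j|\ge\omega/2$ on $\operatorname{supp}\chi$, the fields $z$ and $c$ have size $M/\omega$. Let $A$ be the mean-zero primitive of $c$ in $t$. After substituting $t=x_1/r$, the displacement $rA$ shows that

$$
F\simeq2z\nabla^2w_j-2r\,e_x(A).
$$

The last field has size $Mr/(\omega\lambda)=\omega M$.

Start with $F_0=\chi(\phi(t)-1)\Theta$, which has size $\omega^{29}s_j^2$, and repeat this reduction nineteen times. After substitution, each derivative costs at most $C/s_{j+1}$. We obtain $F_0\simeq2z\nabla^2w_j+F'$, with

$$
|\nabla^iz|\lesssim\omega^{20}s_{j+1}^{2-i},\qquad|\nabla^iF'|\lesssim\omega^{40}s_{j+1}^{2-i}.
$$

Define

$$
w_{j+1}=w_j+z,\qquad S_{j+1}=S_j+\big(1-\chi+\chi\phi(x_1/r)\big)\Theta,\qquad X_{j+1}=X'-F'-\nabla z\otimes\nabla z.
$$

The required identity follows from (1.1), and the bounds on $w_{j+1}$ and $X_{j+1}$ follow from those above. By (4.2), the square root of the added slack has gradient $O(\omega^{10})$. That slack vanishes outside $\{\chi\ne1\}$ and the stripes $\{\phi(x_1/r)\ne0\}$. In the original variables, both have area $O(\omega)$ in every unit square. ∎

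*Proof of Proposition 4.1.* For small $\ell$, the trace and isotropy constant of $S_j$ are bounded by some $\Lambda$ depending only on $\mu$. Use $\epsilon_*(\Lambda)$ in Lemma 4.2, and fix $j$ so that $|X_j|\le\ell^N$. For $g=\mu_1-X_j$, Lemma 4.4 gives a pair $(u,w_j)$ with deficit $S_j+R^\sharp$.

Apply Proposition 3.1 with $\kappa=C/\ell$, $\sigma=1/240$, and $2N+1$ in place of $N$. The new deficit has square integral $O(\ell^N)$ on $\Omega$. By (4.1), the same holds with respect to $\mu$, after a change of in-plane displacement.

Since $\mathcal I(1)\lesssim\omega$ and $\|K_1\|_{L^1}\lesssim1$, the resulting $w_\ell$ satisfies

$$
\ell^2\int_{U\cap\Omega}|\nabla^2w_\ell|^2\lesssim\ell^{-1/240}\omega\to0.
$$

Also $|w_\ell|\lesssim\ell$ and $|\nabla w_\ell|\lesssim1$ everywhere, while $w_\ell=w_j$ off $U$. So $w_\ell$ has the same three limits as $w_j$, and hence as $w_0$. ∎

## 5 Recovery sequences on Lipschitz domains

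It remains to reduce a general tension-free displacement to the setting of Proposition 4.1. We pull back by a diffeomorphism, as is done for more regular maps in [6, 15]. The new point is that the one-sided bound on the strain makes the resulting error uniformly small.

**Lemma 5.1.** *Let $\Omega$ and $p$ satisfy (1.4), and let $u\in BD(\Omega)$ be tension-free. There are $u_n\in W^{1,2}(\Omega)$ with $u_n\to u$ in $L^1$ and $\limsup E_{\rm eff}(u_n,0)\le E_{\rm eff}(u,0)$, such that each $\mu_n=\nabla p\otimes\nabla p-2e(u_n)$ extends to a field as in Proposition 4.1.*

*Proof.* Extend $p$ to a compactly supported element of $W^{2,2}(\mathbb R^2)$. Define

$$
g_{11}=g_{22}=0,\qquad g_{12}=\int_0^{x_1}\!\int_0^{x_2}\det\nabla^2p.
$$

This field is continuous and belongs to $W^{1,1}_{\rm loc}$. Moreover $\nabla p\otimes\nabla p=g+2e(z)$ for some $z\in W^{1,2}_{\rm loc}$. Put $y=u-z$, so that $\mu=g\,dx-2e(y)\ge0$.

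Since $g$ is bounded, $Cx-y(x)$ is a monotone map on each disc in $\Omega$. Suppose $B(x,\delta)\subset\Omega$. Average the monotonicity inequality over the disc of radius $\delta/2$ centered at $x-\delta y(x)/(2|y(x)|)$. For a.e. $x$, this gives

$$
|y(x)|\lesssim\delta+(|y|)_{B(x,\delta)}\lesssim\delta+\delta^{-1}\|y\|_{L^2(B(x,\delta))}=o(1/\delta).\tag{5.1}
$$

The last estimate is uniform in $x$, because $BD(\Omega)\subset L^2(\Omega)$.

A Lipschitz domain admits a smooth, compactly supported vector field $V$ pointing uniformly inward along its boundary. For small $\delta$, the map $\Phi_\delta=\mathrm{id}+\delta V$ sends $\overline\Omega$ into $\Omega$, to distance $\gtrsim\delta$ from the boundary. Put $y_\delta=\nabla\Phi_\delta^T\,y\circ\Phi_\delta$. On a neighborhood of $\overline\Omega$, in the sense of distributions,

$$
e(y_\delta)=\nabla\Phi_\delta^T\big(e(y)\circ\Phi_\delta\big)\nabla\Phi_\delta+\delta\sum_i(y_i\circ\Phi_\delta)\nabla^2V_i.
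$$

By (5.1) and the continuity of $g$, the measure $g\,dx-2e(y_\delta)$ differs from $\nabla\Phi_\delta^T(\mu\circ\Phi_\delta)\nabla\Phi_\delta$ by a uniformly small density. The latter measure is non-negative, and its trace has mass at most $(1+C\delta)\operatorname{tr}\mu(\Omega)$. Also $y_\delta\to y$ in $L^1(\Omega)$.

Mollify at a much smaller scale and subtract $o(1)x$. We obtain smooth $y_n\to y$ such that $\mu_n=g-2e(y_n)$ is positive definite near $\overline\Omega$ and $\limsup\int_\Omega\operatorname{tr}\mu_n\le\operatorname{tr}\mu(\Omega)$. Set $u_n=z+y_n$. For a suitable cutoff $\chi$, the field $\chi\mu_n+(1-\chi)Id$ is the required extension. Its curvature is integrable because $g\in W^{1,1}_{\rm loc}$. ∎

*Proof of Theorem 1.1.* Proposition 2.1 of [12] uses only (1.4). It states that sequences with $E_{b,k,\gamma}\lesssim\gamma_{\rm eff}$ are weakly-$*$ precompact, that their limits have the form $(u,0)$ with $u$ tension-free, and that $\liminf\gamma_{\rm eff}^{-1}E_{b,k,\gamma}\ge E_{\rm eff}(u,0)$ along any sequence converging to such a limit. We therefore need only construct recovery sequences.

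First take one of the $u_n$ from Lemma 5.1, and choose

$$
\ell=\min\big\{(b/k)^{1/4},\,(b/\gamma_{\rm eff})^{1/3}\big\}.
$$

Since $b/\gamma_{\rm eff}\to0$, we have $k\ell^2\le\sqrt{bk}$ and $b\ell^{-2}\le\sqrt{bk}+o(\gamma_{\rm eff})$. By (1.5), $\ell\lesssim\gamma_{\rm eff}^{(1-\alpha)/(3\alpha)}$. We can therefore fix $N$ with $\ell^N\ll\gamma_{\rm eff}$.

Apply Proposition 4.1 to $\mu_n$. The strain of $(u_n+v_\ell,w_\ell)$ is $-\frac12\mathcal D_{\mu_n}(v_\ell,w_\ell)$. By the divergence theorem, its surface energy is

$$
\frac\gamma2\int_\Omega\Big(|\nabla w_\ell|^2+\operatorname{tr}\mathcal D_{\mu_n}(v_\ell,w_\ell)\Big).
$$

Since $\ell\|\nabla^2p\|_{L^2}\to0$, it follows that

$$
\begin{aligned}
E_{b,k,\gamma}(u_n+v_\ell,w_\ell)&\le C\ell^N+\frac12\big(b\ell^{-2}+k\ell^2+\gamma\big)\Big(\int_\Omega\operatorname{tr}\mu_n+o(1)\Big)\\
&\le\gamma_{\rm eff}\big(E_{\rm eff}(u_n,0)+o(1)\big).
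\end{aligned}
$$

Moreover $e(v_\ell)\rightharpoonup0$ in $L^2$. After subtracting rigid motions, Korn's inequality gives $(v_\ell,w_\ell)\to0$ in $L^2$.

For a general tension-free $u$, Lemma 5.1 and a diagonal argument give a sequence converging to $(u,0)$ in $L^1\times L^2$, with $\limsup\gamma_{\rm eff}^{-1}E_{b,k,\gamma}\le E_{\rm eff}(u,0)$. By equi-coercivity, it also converges weakly-$*$. ∎

## 6 Failure at the endpoint

We use a theorem originating with Šverák and proved in [8]: if $w\in W^{2,2}$ on a planar domain and $\det\nabla^2w\ge c>0$ a.e., then $w$ or $-w$ is locally convex.

*Proof of Theorem 1.2.* If $w\in W^{2,2}(\Omega)$ and $\det\nabla^2w=1$, then $\operatorname{tr}\nabla^2w\ge2$ a.e., up to a global sign. Testing against a fixed non-negative bump function gives $\|w\|_{L^2}>c_1$ for some absolute $c_1>0$.

Let $m_n$ be the infimum of the stretching term over all $(u,w)$ with $\|w\|_{L^2}\le c_1$ and $\|\nabla^2w\|_{L^2}\le n^2$. Then $m_n>0$. Otherwise, the heights of a minimizing sequence would subconverge weakly in $W^{2,2}$ and strongly in $W^{1,4}$. Applying $\mathcal K$ to the strains would show that the limit satisfies $\det\nabla^2w=1$, contradicting the choice of $c_1$.

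Choose $b_n$ and $k_n$ by

$$
\sqrt{b_n/k_n}=n^{-2},\qquad\sqrt{b_nk_n}=\min\{m_n,1\}/n.
$$

With $\gamma=0$, these satisfy (1.4). Every competitor either has stretching energy at least $m_n$ or violates one of the two constraints. Hence, for large $n$,

$$
\frac{E_{b_n,k_n,0}(u,w)}{\sqrt{b_nk_n}}\ge\min\Big\{n,\ \frac{c_1^2n^2}2,\ \frac{(n^2-\|\nabla^2p\|_{L^2})^2}{2n^2}\Big\}\to\infty.\qquad∎
$$
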